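# Hyperkähler metrics on Coulomb branches and symplectic resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct hyperkähler metrics with the predicted twistor space on all Braverman–Finkelberg–Nakajima Coulomb branches, for arbitrary masses and finite gauge couplings. They are complete whenever the Coulomb branch is smooth. We also show that every conical symplectic resolution carries a complete hyperkähler metric. Both families are twistor quotients of singular hyperkähler cones. To identify the twistor spaces of these cones, we prove the quasi-regularity conjecture of Namikawa and Odaka.

## 1. Introduction

Bielawski [B2] asked when a complex-symplectic quotient is hyperkähler. He also interpreted the generalized Legendre transform through twistor spaces with Lagrangian fibrations. In both settings a candidate twistor space is easy to write down. The difficulty is to show that twistor lines fill it and define a positive, complete metric. We solve this problem for two large classes of spaces.

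### Conventions

A hyperkähler manifold has complex structures $I_j$, Kähler forms $\omega_j$, and
$$\sigma=\omega_2+i\omega_3,\qquad \Omega_\zeta=\sigma+2i\zeta\omega_1+\zeta^2\bar\sigma .$$
Hamiltonian fields are defined by $\iota_{v_f}\sigma=df$.

Suppose $\Theta_\zeta$, $\zeta\in\mathbb C^*$, is a holomorphic family of automorphisms of a symplectic variety $Y$ with $\Theta_\zeta^*\sigma=\zeta^{-2}\sigma$. Write $\mathrm{Tw}(Y,\Theta)$ for two copies of $\mathbb C\times Y$ glued by $(\zeta,x)\mapsto(\zeta^{-1},\Theta_\zeta x)$. Twistor spaces are compared as holomorphic fibrations over $\mathbb P^1$ with an $\mathcal O(2)$-valued fibrewise symplectic form.

Let a torus $T$ act on an affine $Y$ with moment map $\nu$, and let $m=(m_{\mathbb R},m_{\mathbb C})\in\mathfrak t^*_{\mathbb R}\otimes\mathbb R^3$. Let $C(x)$ be the cone spanned by the weights of the eigenfunctions not vanishing at $x$. The point $x$ is *semistable* if $m_{\mathbb R}\in C(x)$, and *stable* if $m_{\mathbb R}$ is interior to $C(x)$. Let $Y_m$ be the GIT quotient of the semistable part of $\nu^{-1}(m_{\mathbb C})$. The *fibrewise reduction* of $\mathrm{Tw}(Y,\Theta)$ at $m$ uses, over $\zeta$, the rotated level
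$$\big((1-|\zeta|^2)m_{\mathbb R}+2\,\mathrm{Re}(\bar\zeta m_{\mathbb C}),\ \ m_{\mathbb C}-2\zeta m_{\mathbb R}-\zeta^2\bar m_{\mathbb C}\big).$$

A metric on the smooth locus of a variety is *complete at infinity* if every curve of finite length is relatively compact in the variety. For a smooth variety this is ordinary completeness.

### Results

Let $1\to G\to\tilde G\to T_F\to1$ be an extension of a torus, possibly trivial, by a connected reductive group. Let $N$ be a representation of $\tilde G$, with weights $\chi$ listed with multiplicity. The Coulomb branch $M=\mathcal M_C(\tilde G,N)$ of [BFN] is birational to $(\mathfrak h\times\check T)/W$. Here $\mathfrak h$ is a Cartan subalgebra, with coordinate $a$, and the dual torus $\check T$ has characters $y^\lambda$.

The torus dual to $T_F$ acts on $M$. Its reduction $M_m$ is the Coulomb branch of $(G,N)$ with masses $m$, and $M_0=\mathcal M_C(G,N)$.

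**Theorem 1.** *For every $m$ and every $W$-invariant inner product $\kappa$ on $\mathfrak h_{\mathbb R}$, the smooth locus of $M_m$ has a hyperkähler metric that is complete at infinity and induces the given holomorphic symplectic form. Its twistor space is the fibrewise smooth locus of the reduction at $m$ of $\mathrm{Tw}(M,\Theta)$, where*
$$\Theta_\zeta:\quad a\mapsto\zeta^{-2}a,\qquad y^\lambda\mapsto \zeta^{-\sum_\chi\chi(\lambda)}\,e^{\kappa(a,\lambda)/\zeta}\,y^\lambda. \tag{1}$$
*For $m=0$ there is an isometric $SU(2)$-action rotating the complex structures.*

The theory need not be good, and $M$ need not be conical.

A *conical symplectic variety* is an affine variety with symplectic singularities, whose coordinate ring is positively graded and whose symplectic form is homogeneous.

**Theorem 2.** *Let $Q$ be a projective symplectic resolution of a conical symplectic variety. Let $Q_b$ be any fibre of its universal Poisson deformation, for instance $Q$ itself. For every ample class $\alpha\in H^2(Q,\mathbb R)$, the manifold $Q_b$ has a complete hyperkähler metric of Euclidean volume growth, with Kähler class $\alpha$ and the given holomorphic symplectic form. This metric is a hyperkähler quotient of a cone by a torus.*

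**Theorem 3.** *Let $(X,\sigma)$ be a conical symplectic variety. Let $\mathsf G$ be a connected reductive group of graded symplectic automorphisms, and $K\subset\mathsf G$ a compact connected subgroup.*

1. *There is a $\mathbb C^*$-action $\delta$ with positive weights, commuting with $\mathsf G$ and the given grading, such that $\delta_s^*\sigma=s^2\sigma$ and the weight valuation of $\delta$ minimizes normalized volume.*
2. *$X_{\rm reg}$ has a $K$-invariant hyperkähler cone metric with holomorphic symplectic form $\sigma$ and dilations $\delta_s$, $s>0$.*
3. *The fields $I_j(r\partial_r)$ integrate to an isometric $SU(2)$-action on $X_{\rm reg}$. The twistor space is $\mathrm{Tw}(X_{\rm reg},\delta_{1/\zeta})$.*

### Previous work

**Coulomb branches.** These metrics are predicted by gauge theory [SW]. The twistor space (1) was proposed by Bullimore–Dimofte–Gaiotto [BDG] and studied by Bielawski–Foscolo [BF1], who conjectured existence and completeness. Complete metrics were known in cases with a quotient or gauge-theoretic model, such as abelian $G$, $N=0$, monopole spaces and bow varieties. Theorem 1 proves existence and completeness for all $(G,N)$.

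**Resolutions.** Theorem 2 extends Kronheimer's ALE existence theorem to all conical symplectic resolutions. The problem appears in [BPW, Remark 2.3] and [BF2, Conjecture 2.18]. Kotani [Ko] describes the twistor spaces of algebraic metrics of this kind, given their existence. Liu [L] constructs complete Ricci-flat Kähler metrics with prescribed asymptotic cone in great generality. What is new in Theorem 2 is the hyperkähler structure and the quotient construction.

**Cones.** Following Namikawa–Odaka [NO], Xu–Zhuang [XZ] proved that symplectic singularities are conical, and Odaka [O] proved that they have hyperkähler cone metrics. Quasi-regularity and the $SU(2)$-action were known for isolated singularities and under other additional hypotheses. The general case is [NO, Conjecture 4.11], left open in [O]. Theorem 3 proves it.

**Scope.** The proofs use the preprints [XZ, O], through the statements in §2.1. We do not prove the QALF asymptotics expected in [BF1]. Nor do we prove that the metric of Theorem 1 is independent of the auxiliary representations chosen in §4, although its twistor space is.

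## 2. Proof of Theorem 3

### 2.1. The cone metric

Write $X=\operatorname{Spec}R$, with vertex $o$, dimension $2n$ and smooth locus $X^\circ$. We use the following results.

**(K1)** [XZ, Theorems 1.1, 1.2, 1.6, 2.1]. Normalized volume at $o$ has a unique minimizer $v$ of log discrepancy $2n$. It is the weight valuation of a positive real grading of $R$, with Euler derivation $\xi$. For such a grading, the lowest component of $\sigma$ is nondegenerate and has weight $2$.

**(K2)** [O, Theorems 1.1, 1.2, Corollary 1.3, Lemma 2.1]. $X^\circ$ has a Ricci-flat Kähler cone metric with Euler field $E=r\partial_r=\xi+\bar\xi$. The radius $r$ is uniformly comparable to a continuous, proper, homogeneous function on $X$ that is positive off $o$. Holomorphic $2$-forms of weight $2$ are parallel.

**(K3)** [O, §2.3]. Pull this metric back to a log resolution. Over compact subsets of $X\setminus\{o\}$, it is bounded below by a smooth Hermitian metric times a power of the norm of a defining section of the exceptional divisor.

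We first make $\xi$ equivariant. By uniqueness, $\mathbb C^*\times\mathsf G$ preserves the filtration defined by $v$. Average $\xi$ over a maximal compact subgroup. The result is an invariant derivation that still induces the Euler derivation on $\operatorname{gr}_vR$. It preserves the finite-dimensional weight spaces of $\mathbb C^*$. On each of them it is diagonalizable, because it acts by distinct scalars on the successive quotients of the filtration. Thus it defines an invariant grading $R\cong\operatorname{gr}_vR$, which we use from now on.

Let $\sigma_2$ be the lowest component of $\sigma$, and put $\sigma_t=\sigma_2+t(\sigma-\sigma_2)$. The function $\sigma_t^n/\sigma_2^n$ is $\mathbb C^*$-invariant, hence constant, hence equal to $1$. Contracting the homogeneous components of $\sigma-\sigma_2$ with $\xi$ gives an equivariant primitive. The resulting Moser vector field is $\mathbb C^*\times\mathsf G$-invariant, so it integrates on each finite-dimensional weight space. After transporting $\xi$ by its flow, we may assume $\sigma=\sigma_2$.

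If $o$ is smooth, then $v$ is the order of vanishing and a flat metric proves the theorem. Assume therefore that $o\notin X^\circ$.

By (K2), $\operatorname{Re}\sigma=g(A\cdot,\cdot)$, where $A$ is parallel, skew, invertible and anticommutes with $I_1$. Replace $g$ by $g((-A^2)^{1/2}\cdot,\cdot)$. This metric is hyperkähler with form $\sigma$. It has the same connection as the old one and is uniformly equivalent to it. In particular $\nabla E=\mathrm{Id}$, and (K2) and (K3) persist.

The function $\rho=r^2/2$ is a Kähler potential for every complex structure. Being locally bounded, it extends to a plurisubharmonic (psh) function on the normal space $X$.

### 2.2. An integrability lemma

Put $\ell=-\log\sum|s_i|^2$, where the $s_i$ generate the ideal of $\operatorname{Sing}X$. Fix a smooth function $\eta$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\eta_j=\eta(\ell/j)$. Similar cutoffs are used in [O, §2].

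**Lemma 2.1.** *On each annulus $\{r_0<r<r_1\}$ with $0<r_0<r_1<\infty$, there is $B>0$ such that, as $j\to\infty$,*
$$|\nabla\eta_j|+|\Delta\eta_j|=O(e^{Bj/2}),\qquad j\!\int(|\nabla\eta_j|+|\Delta\eta_j|)\to0,\qquad\int|\nabla\eta_j|^2\to0 .$$

*Proof.* The pointwise bound follows from (K3).

Work on a log resolution of the ideal $(s_i)$. There $i\partial\bar\partial(-\ell)$ is the sum of a smooth semipositive form and an effective exceptional divisor. Consider the locally finite Bedford–Taylor measure
$$\mathsf m=i\partial\bar\partial(-\ell)\wedge(i\partial\bar\partial\rho)^{2n-1}.$$
The divisor contributes zero, since $\rho$ is pulled back from $X$ and the divisor has image of dimension at most $2n-2$. The smooth term does not charge analytic sets, since $\rho$ is locally bounded. So $\mathsf m$ has no mass on the exceptional set, and $\int_{\ell>j}|\Delta\ell|\to0$.

Choose a smooth convex function $\gamma$ that is constant on $(-\infty,-3]$, equals $t$ for $t\ge-\frac12$, and has $\gamma''>0$ on $[-2,-1]$. The psh functions $j\gamma(-\ell/j)$ decrease to $-\ell$. The corresponding measures $\mathsf m_j$ therefore converge weakly to $\mathsf m$. They agree with $\mathsf m$ on $\{\ell<j/2\}$, so their local masses on $\{\ell\ge j/2\}$ tend to zero. In particular,
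$$j^{-1}\int_{j<\ell<2j}|\nabla\ell|^2\to0 .$$

Finally, the volume form is a multiple of $\sigma^n\wedge\bar\sigma^n$, which is smooth on the resolution. Hence $\ell$ is integrable and $j\operatorname{vol}\{\ell>j\}\to0$. These three limits and Cauchy–Schwarz prove the lemma. ∎

Below, $L^2$ means square-integrable on every annulus.

**Lemma 2.2.** *If $u\in C^\infty(X^\circ,\mathbb C)$ and $u,\bar\partial u\in L^2$, then $du\in L^2$.*

*Proof.* For $\tau>0$ put $\phi(z)=\tau^2\log(1+|z|^2/\tau^2)$. Then
$$\phi\le|z|^2,\qquad|\phi_z|\le\min(|z|,\tau),\qquad \phi_{z\bar z}=(1+|z|^2/\tau^2)^{-2}.$$
We have
$$i\phi_{\bar z}(u)\,d\bar u=i\bar\partial(\phi(u))+i\big(\phi_{\bar z}(u)\,\partial\bar u-\phi_z(u)\,\bar\partial u\big).$$
Apply $d$, wedge with $\omega_1^{2n-1}$, and integrate against a test function $\psi\ge0$ compactly supported in $X^\circ$. Integration by parts gives
$$\int\psi\,\phi_{z\bar z}(u)\big(|\partial u|^2-|\bar\partial u|^2\big)\le C\!\int\phi(u)|\Delta\psi|+C\!\int\min(|u|,\tau)\,|\bar\partial u|\,|\nabla\psi| ,$$
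where $C$ depends only on $n$.

Take $\psi=\psi_0(r)\eta_j$, with $\psi_0$ a radial cutoff. We have
$$\phi(u)\le\tau^2Bj+e^{-Bj}|u|^2 .$$
By Lemma 2.1, every term containing a derivative of $\eta_j$ tends to zero. The other terms on the right are bounded independently of $j$ and $\tau$, because $u,\bar\partial u\in L^2$. Let $j\to\infty$, then $\tau\to\infty$, and apply Fatou's lemma. ∎

### 2.3. The weights are integers

The fields $I_jE$ are Killing, preserve $r$, and span $\mathfrak{su}(2)$. Put
$$\Phi=\tfrac12(I_2-iI_3),\qquad F=\Phi E .$$
Then $(-\bar F,-iI_1E,F)$ is an $\mathfrak{sl}_2$-triple. Since $\nabla F=\Phi$, we have $L_FI_1=2i\Phi$ and $L_F\Phi=0$.

Let $0\ne f\in R$ have weight $d$, and put $u_k=F^kf$. Then $\bar Ff=0$ and $-i(I_1E)f=d\cdot f$. Induction gives
$$\bar\partial u_{k+1}=(k+1)\,du_k\circ\Phi,\qquad-\bar Fu_{k+1}=(k+1)(d-k)\,u_k. \tag{2}$$
If $du_k\in L^2$, then $u_{k+1}$ and $\bar\partial u_{k+1}$ lie in $L^2$. Starting with $u_0$, Lemma 2.2 therefore shows that all $u_k$ and $du_k$ lie in $L^2$.

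Use the inner product $\int\psi_0(r)u\bar w$. For functions with $u,w,du,dw\in L^2$, we have $\langle Fu,w\rangle=-\langle u,\bar Fw\rangle$. For bounded functions this follows by inserting $\eta_j$, and the general case follows by truncation. So (2) yields
$$\|u_{k+1}\|^2=(k+1)(d-k)\|u_k\|^2 .$$
Positivity forces $d\in\mathbb Z$ and $u_{d+1}=0$. Thus $\xi$ generates a $\mathbb C^*$-action $\delta$, which proves (1) of the theorem.

Moreover, $f$ is a highest weight vector of a finite-dimensional $\mathfrak{su}(2)$-module. The image of $\Phi$ is $T^{1,0}$, so (2) with $k=d$ shows that $F^df$ is antiholomorphic.

### 2.4. Integrating the action

The metric is real analytic. Embed $X\subset\mathbb C^p$ by homogeneous generators, and let $\mathcal V$ be the finite-dimensional $\mathfrak{su}(2)$-module they generate. Let $\iota:X^\circ\to\mathcal V^*$ be evaluation, and let $\mathrm{pr}:\mathcal V^*\to\mathbb C^p$ be the natural projection. For $g\in SU(2)$ put
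$$\varphi_g=\mathrm{pr}\circ g\circ\iota .$$
Near $\{1\}\times X^\circ$ this is the local action. By analytic continuation, $\varphi_g$ maps $X^\circ$ into $X$ and is holomorphic for the rotated complex structure $I_g$ on its source. Likewise, for homogeneous $f\in R$, the function $f\circ\varphi_g$ is the translate of $f$ in the module it generates. We must show that $\varphi_g$ avoids $\operatorname{Sing}X$.

Fix $x\in X^\circ$. Choose a homogeneous $f$ vanishing on $\operatorname{Sing}X$ with $f(x)\ne0$. As $f$ is a highest weight vector, $g\mapsto f(\varphi_gx)$ is a nonzero holomorphic section of $\mathcal O(\deg f)$ on $U(1)\backslash SU(2)$. So $\varphi_gx\in X^\circ$ outside finitely many circles in $SU(2)$.

It follows that the open set $\{(g,x):\varphi_gx\in X^\circ\}$ is connected. By analyticity, the identities
$$\iota(\varphi_gx)=g\,\iota(x),\qquad\rho(\varphi_gx)=\rho(x) \tag{3}$$
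hold throughout this set.

Now fix $g$. Since $f\circ\varphi_g\ne0$ whenever $f\neq0$, the set $\varphi_g^{-1}(\operatorname{Sing}X)$ is a proper $I_g$-analytic subset. On its complement, (3) shows that $\varphi_g$ is injective and that $\rho\circ\varphi_g=\rho$. Both sides of this last equality are $I_g$-psh, so it holds on all of $X^\circ$.

A strictly psh function is not constant on any positive-dimensional analytic set. Hence $\varphi_g$ has discrete fibres. Locally it is then a finite map of degree one onto an open subset of the normal space $X$, so it is a local biholomorphism. Thus $\varphi_g(X^\circ)\subset X^\circ$, and (3) gives the $SU(2)$-action.

### 2.5. The twistor space and $K$-invariance

Define $x_\zeta$ by $f(x_\zeta)=(e^{-\zeta F}f)(x)$ for $f\in R$. It depends polynomially on $\zeta$. By the Iwasawa decomposition of $SL_2(\mathbb C)$, the map $x\mapsto x_\zeta$ is an element of $SU(2)$ followed by dilation by $(1+|\zeta|^2)^{1/2}$. Thus it is a diffeomorphism of $X^\circ$.

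Direct computation gives
$$\iota_F\sigma=-2\partial\rho,\qquad L_F\sigma=-2i\omega_1,\qquad L_F\omega_1=i\bar\sigma,\qquad L_F\bar\sigma=0 .$$
So this diffeomorphism pulls $\sigma$ back to $e^{-\zeta L_F}\sigma=\Omega_\zeta$. The diffeomorphisms $x\mapsto\delta_{1/\zeta}x_\zeta$ extend over $\zeta=\infty$ in the same way. These are the two twistor charts, which proves (3) of the theorem.

Finally, let $\Gamma$ be the identity component of the group of automorphisms of $(X,\sigma,\delta)$. Its Lie algebra is $\{v_f:f\in R_2\}$, where $R_2$ is the weight-$2$ subspace. We have $v_f\rho=\frac12Ff$, so the real flow of $v_f$ preserves $\rho$ exactly when $Ff$ is imaginary.

The space $F(R_2)\cong R_2$ is closed under conjugation. Indeed, $f'=\overline{F^2f}$ lies in $R_2$, and $Ff'=-2\overline{Ff}$ by (2). The stabilizer of $\rho$ in $\Gamma$ is compact, since it preserves the $L^2$ norms on the weight spaces. It is therefore a compact real form of $\Gamma$. Hence $K$ is conjugate into it, and pulling back the metric by an element of $\Gamma$ makes it $K$-invariant. This proves Theorem 3. ∎

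## 3. Twistor quotients of cones

### 3.1. Nahm's equations

In $\mathfrak{sl}_n$ let $e=\sum E_{k,k+1}$. Choose a diagonal Hermitian form for which $(e,h,e^*)$ is an $\mathfrak{sl}_2$-triple. Let $S=e+\ker\operatorname{ad}e^*$ be the Kostant slice. For $T_0$ skew-Hermitian and $A$ Hermitian, put
$$\alpha=T_0+A+\zeta B^*,\qquad\beta=B-2\zeta A-\zeta^2B^*.$$
Nahm's equations say that $\beta'+[\alpha,\beta]=0$ for all $\zeta$. Let $\mathcal N_c$ be the space of solutions on $(0,c]$ with poles $A\sim h/2s$ and $B\sim e/s$ at $s=0$, modulo gauge transformations trivial at both ends.

We use the following standard facts [B1].

- The $L^2$ metric on $\mathcal N_c$ is complete and hyperkähler.
- Gauge transformations at $s=c$ give an $SU(n)$-action with moment map $-\beta(c)$. It commutes with an isometric $SU(2)$-action rotating the complex structures.
- For each $\zeta$ there is a unique solution of $P'+\alpha P=0$ with $b:=P^{-1}\beta P\in S$ and $Ps^{h/2}\to\exp(\zeta e^*)$ as $s\to0$. The pair $(P(c),b)$ identifies $(\mathcal N_c,\Omega_\zeta)$ with the symplectic submanifold $SL_n\times S$ of $T^*SL_n$.

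Near $\zeta=\infty$ one uses $\tilde\alpha=\alpha+\beta/\zeta$ and $\tilde\beta=\beta/\zeta^2$. The corresponding solution is
$$\tilde P=P\exp(-sb/\zeta)\,\zeta^{-h}. \tag{4}$$
Indeed, $\tilde P'+\tilde\alpha\tilde P=0$ and $\tilde P^{-1}\tilde\beta\tilde P\in S$. Also, $\tilde Ps^{h/2}$ tends to the image of $\left(\begin{smallmatrix}1/\zeta&-1\\1&0\end{smallmatrix}\right)$ under the principal homomorphism, which is regular at $\zeta=\infty$.

The Killing field of $\xi\in\mathfrak{su}(n)$ is represented by an infinitesimal gauge transformation $u$ with $u(0)=0$ and $u(c)=\xi$. Hence, everywhere on $\mathcal N_c$,
$$|\xi_{\mathcal N}|^2\ge\int_0^c|u'+[T_0,u]|^2\,ds\ge|\xi|^2/c. \tag{5}$$

### 3.2. The quotient

Let $X$ and $\delta$ be as in Theorem 3, with $\mathsf G=H\times T$. Here $H=\prod SL_{n_j}$, possibly trivial, and $T$ is a torus. Let $\mu=(\mu_j)$ and $\nu$ be the homogeneous moment maps. Write $S$ and $h$ for the products over $j$, and fix numbers $c_j>0$. Put
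$$Y=\mu^{-1}(S),\qquad\delta'_s=s^{-h}\delta_s,\qquad q=\tfrac12\sum c_j\operatorname{tr}\mu_j^2,\qquad\Theta_\zeta=\delta'_{1/\zeta}\circ\exp(v_q/\zeta).$$
The map $H\times Y\to X$ is smooth, being a base change of $H\times S\to\operatorname{Lie}H$. So $Y$ is normal and $Y_{\rm reg}=Y\cap X^\circ$.

Let $Y_m^\circ\subset Y_m$ be the image of the stable points of $Y_{\rm reg}\cap\nu^{-1}(m_{\mathbb C})$ with trivial stabilizer. The next result extends the slice construction of [B1, B2] to our singular cones.

**Proposition 3.1.** *$Y_m^\circ$ is hyperkähler. Its twistor space is the corresponding open part of the reduction of $\mathrm{Tw}(Y,\Theta)$ at $m$. Curves of finite length in $Y_m^\circ$ are relatively compact in $Y_m$. If $m=0$, there is an isometric $SU(2)$-action rotating the complex structures.*

*Proof.* Let $\mathcal N=\prod\mathcal N_{c_j}$, and let $K$ be the product of the groups $SU(n_j)$ and the compact torus of $T$. Take the hyperkähler quotient [HKLR], at level $(0,m)$, of the locus in $X^\circ\times\mathcal N$ where $K$ acts freely. For $m=0$ it inherits the $SU(2)$-action.

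*The complex quotient.* In a twistor chart, the complex moment map equation for $H$ is $\mu(x)=\operatorname{Ad}(P)b$, where now $P=P(c)$. The map $(x,P,b)\mapsto P^{-1}x$ identifies its solution set modulo $H$ with $Y_{\rm reg}$. Since $\{1\}\times S$ is isotropic, the reduced form is $\sigma|_Y$.

The flow of $v_q$ is $x\mapsto\prod_j\exp(tc_j\mu_j(x))\,x$. So Theorem 3 and (4) show that the transition function is $\Theta_\zeta$.

*The real equation.* We claim that the free orbit of $x\in Y_{\rm reg}$ meets the real level set exactly when $x$ is stable. The argument is the same in every complex structure, so take $\zeta=0$.

The solutions correspond to critical points of the geodesically convex Kempf–Ness function
$$\Psi(g,\lambda)=\rho(ge^\lambda x)+\Psi_{\mathcal N}(g)-2\langle m_{\mathbb R},\lambda\rangle,\qquad g\in H,\ \lambda\in\mathfrak t_{\mathbb R}.$$
Here $\Psi_{\mathcal N}$ is the Kempf–Ness function of $(1,\mu(x))\in\mathcal N$. By (5) it is uniformly convex. Thus $\Psi_{\mathcal N}(g)\ge\epsilon\,d(g)^2-C$, where $d$ is distance from the base point in the symmetric space of $H$.

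Choose homogeneous $T$-eigenfunctions generating $R$. Let $p(\lambda)$ be the maximum of $0$ and the numbers $\langle w,\lambda\rangle$, where $w$ runs over the weights of the generators $f$ with $f(x)\neq0$. For each such $f$, (K2) gives
$$e^{\langle w,\lambda\rangle}|f(x)|\le Ce^{Cd(g)}\rho(ge^\lambda x)^{\deg f/2}.$$
Therefore $p(\lambda)^2\le C\big(1+d(g)^2+\rho(ge^\lambda x)\big)$.

If $x$ is stable, then $\langle m_{\mathbb R},\lambda\rangle+\epsilon|\lambda|\le Cp(\lambda)$. These inequalities show that $\Psi$ is proper and bounded below, so it has a minimum.

Conversely, on a free orbit $\Psi$ is strictly convex. A critical point is then unique modulo $K$, and its existence makes $\Psi$ proper. If $\lambda\ne0$ is nonpositive on $C(x)$, then $e^{s\lambda}x$ is bounded as $s\to+\infty$, so $\langle m_{\mathbb R},\lambda\rangle<0$. This says that $x$ is stable. The claim follows, and with it the identification of the quotient and its twistor space.

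*Completeness.* Lift a curve of finite length horizontally to the level set. Its $\mathcal N$-component converges. Its $X$-component is relatively compact in $X$, because $r$ is $1$-Lipschitz.

At points of the level set, convexity gives $\rho(e^\lambda x)\ge2\langle m_{\mathbb R},\lambda\rangle$ for all $\lambda$. Replace $\rho$ by a continuous majorant from (K2). The inequality then passes to limit points. Hence $\langle m_{\mathbb R},\lambda\rangle\le0$ whenever $\lambda$ is nonpositive on the cone of a limit point, so all limit points are semistable.

As $H$ preserves semistability, the curve $P^{-1}x$ stays in a compact subset of the semistable locus of $Y\cap\nu^{-1}(m_{\mathbb C})$. Its image is relatively compact in $Y_m$. ∎

**Lemma 3.2.** *Suppose that $Y$ is irreducible, that $T$ acts faithfully on $Y$, and that no nonzero cocharacter of $T$ annihilates $m$. Then $Y_m^\circ=(Y_m)_{\rm reg}$.*

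*Proof.* Suppose $x\in\nu^{-1}(m_{\mathbb C})$ is semistable but not stable. Then there is a cocharacter $\lambda\ne0$ with $\langle m_{\mathbb R},\lambda\rangle=0$ for which $e^{s\lambda}x$ converges to a $\lambda$-fixed point.

The finitely many symplectic leaves of $X$ [Ka] are $\delta$-invariant. On each leaf, Euler's identity gives $2\langle\nu,\lambda\rangle=\sigma_{\rm leaf}(\lambda_X,E)$, which vanishes at fixed points. Thus $\langle m_{\mathbb C},\lambda\rangle=0$, a contradiction. So all semistable points of the level set are stable.

At a stable $x\in Y$, choose eigenfunctions $u_1,\dots,u_k$, with $k=\dim T$, that are nonzero at $x$ and have independent weights. The $2k$ functions $\nu_i,\log u_i$ have an invertible matrix of Poisson brackets. Their Hamiltonian flows give a local decomposition
$$Y\cong\Sigma\times\mathbb C^{2k},\qquad\Sigma=\{\nu=m_{\mathbb C},\ u=u(x)\}.$$
Thus $\Sigma$ is normal, with symplectic smooth locus. The germ of $Y_m$ is $\Sigma/T_x$, where the finite stabilizer $T_x$ acts symplectically. The quotient map is therefore unramified in codimension one.

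If $\Sigma/T_x$ is smooth, purity of the branch locus shows that $\Sigma$ is smooth and that $T_x$ acts trivially on it. The group $T_x$ also fixes the $2k$ functions. So it acts trivially near $x$, and is trivial by faithfulness. The reverse inclusion is clear. ∎

## 4. Proof of Theorem 1

By [BFN, Proposition 3.18] and reduction in stages, we may replace $T_F$ by the smallest subtorus whose Lie algebra contains the three components of $m$. Then no nonzero cocharacter of its dual $T$ annihilates $m$ or any rotation of $m$. For the rest of this section we write $G$ for $\tilde G$.

We will realize $M$ as a slice $Y$ in a cone by attaching the quiver tails $T[SU(n)]$ of Gaiotto–Witten [GW]. Their relation to the regular representation is studied in [BFN2]. The idea of introducing the coupling through Nahm's equations also appears in [BF1], with a different auxiliary space.

### 4.1. Facts about Coulomb branches

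Write $\mathcal A(G,N)=\mathbb C[\mathcal M_C(G,N)]$. The following facts are from [BFN, §§2(iii), 4–6], together with [Be] for symplectic singularities.

**(C1)** $\mathcal A(G,N)$ is a finitely generated Poisson subalgebra of $\mathbb C(\mathfrak h\times\check T)^W$, for the form $\sigma=\sum d\log y_i\wedge da_i$. It contains $\mathbb C[\mathfrak h]^W$. Its spectrum has symplectic singularities, and equals $(\mathfrak h\times\check T)/W$ away from the root and weight hyperplanes.

**(C2)** It is graded by $\pi_1(G)$. It is also graded by $\deg a=2$ and $\deg y^\lambda=\sum_\chi\chi(\lambda)$. As a bigraded vector space it is $\bigoplus_{\lambda\text{ dominant}}\mathbb C[\mathfrak h]^{W_\lambda}$. The summand of $\lambda$ has class $[\lambda]$, and its degree is shifted by
$$D(\lambda)=\sum_\chi|\chi(\lambda)|-\sum_{\text{all roots }\alpha}|\alpha(\lambda)|.$$

**(C3)** We have $\mathcal A(G,N\oplus N_1)\subset\mathcal A(G,N)$, with equality after inverting the product of the nonzero weights of $N_1$. If $L$ acts trivially on $N$, then $\mathcal A(G\times L,N)=\mathcal A(G,N)\otimes\mathcal A(L,0)$.

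**(C4)** For minuscule $\lambda_0$, the algebra contains
$$\sum_{\lambda\in W\lambda_0}\frac{\prod_{\chi(\lambda)<0}\chi^{-\chi(\lambda)}}{\prod_{\alpha(\lambda)=1}\alpha}\;y^\lambda .$$

### 4.2. The auxiliary cone

Write
$$\kappa(a,a)=\sum_jc_j\operatorname{tr}_{V_j}(a^2),\qquad c_j>0,$$
for representations $G\to SL(V_j)$. To see that this is possible, use the adjoint representations of the simple factors and the sums $\theta\oplus\theta^{-1}$ for characters $\theta$ of $G$. On the centre, a positive definite form is a positive combination of squares of integral linear forms.

For a list of numbers $x$, put $d(x)=\sum_{i<i'}|x_i-x_{i'}|$. Then $\|\lambda\|=\sum_jd(\lambda|_{V_j})$ is a norm on $\mathfrak h_{\mathbb R}$. Replacing $(V_j,c_j)$ by $(V_j^{\oplus p},c_j/p)$ multiplies this norm by $p^2$. So we may assume
$$D(\lambda)+\|\lambda\|\ge3\quad\text{for all cocharacters }\lambda\ne0. \tag{6}$$

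Identify $V_j=\mathbb C^{n_j}$, and put
$$L=\prod_j\prod_{k=1}^{n_j-1}GL_k,\qquad N_1=\bigoplus_j\bigoplus_{k=1}^{n_j-1}\operatorname{Hom}(\mathbb C^{k+1},\mathbb C^k),\qquad X=\mathcal M_C(G\times L,\,N\oplus N_1).$$
Let $\delta$ be the $\mathbb C^*$-action on $X$ from (C2). Let $Z$ be the torus acting through the grading by $\pi_1(G\times L)$ modulo torsion. It contains $T$.

**Lemma 4.1.** *The action $\delta$ makes $X$ conical. Every $Z$-invariant function of degree $2$ is a Hamiltonian for an element of $\operatorname{Lie}Z$.*

*Proof.* A cocharacter of $G\times L$ consists of $\lambda$ and, for each tail, lists $x_k\in\mathbb Z^k$ with $k<n$. We suppress the index $j$. Put $x_n=\lambda|_V$. For $\tau\in\mathbb Z+\frac12$, let $r_k(\tau)$ count the entries of $x_k$ above $\tau$, and put $b_k=r_{k+1}-r_k$. Counting pairs separated by $\tau$ gives
$$\sum_{i,i'}|x_{ki}-x_{k+1,i'}|-d(x_k)-d(x_{k+1})=\sum_\tau b_k(\tau)(b_k(\tau)-1).$$
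So the degree shift of this cocharacter is
$$D(\lambda)+\|\lambda\|+\sum_{j,k,\tau}b_k(\tau)(b_k(\tau)-1).$$
All terms of the last sum are nonnegative. If $\lambda\ne0$, the shift is at least $3$ by (6).

Suppose $\lambda=0$. A positive entry forces some $b_k(\frac12)\le-1$, and a negative entry forces some $b_k(-\frac12)\ge2$. Each case contributes at least $2$. A nonzero cocharacter of this kind with trivial $Z$-weight has entries of both signs, so its shift is at least $4$.

Thus the grading is positive. The $Z$-invariant functions of degree $2$ come only from the zero cocharacter. They are the Weyl-invariant linear functions on the Cartan subalgebra, which are the Hamiltonians of $Z$. ∎

Let $(w_{ki},z_{ki})$ be the coordinates $(a,y)$ for the factor $GL_k$ of a tail. Put
$$p_0=1,\qquad p_k(t)=\prod_i(t-w_{ki}),\qquad p_n(t)=\det(t-a|_V).$$
We use the classical limit of the Gelfand–Tsetlin formulas [Mo]. It gives an $\mathfrak{sl}_n$-valued moment map $\mu$ whose upper left $k\times k$ block has characteristic polynomial $p_k$, with
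$$\mu_{k,k+1}=\sum_i\frac{p_{k-1}(w_{ki})}{p_k'(w_{ki})}z_{ki},\qquad\mu_{k+1,k}=-\sum_i\frac{p_{k+1}(w_{ki})}{p_k'(w_{ki})}z_{ki}^{-1}. \tag{7}$$
By (C4) these entries are regular functions of degree $2$ on $X$. They generate the other entries under Poisson brackets. Their Hamiltonian fields preserve the finite-dimensional graded pieces, so they integrate to an action of $H=\prod SL_{n_j}$. This action is normalized by $Z$, commutes with $T$, and fixes $\mathbb C[\mathfrak h]^W$.

**Lemma 4.2.** *The dilation provided by Theorem 3 for the group $H\cdot Z$ is $\delta$.*

*Proof.* Write its generator as $\xi_\delta+\eta$. The field $\eta$ is symplectic, has degree zero and is $Z$-invariant. By Lemma 4.1 it lies in $\operatorname{Lie}Z$, and it has real weights.

The involution $\lambda\mapsto-w_0\lambda$ in (C2) preserves degrees and reverses $Z$-weights. Thus $\xi_\delta-\eta$ is also a positive grading, with the same Hilbert series as $\xi_\delta+\eta$. It has the same log discrepancy, since $\sigma$ has weight $2$ for both. It therefore also minimizes normalized volume. Uniqueness gives $\eta=0$. ∎

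### 4.3. Removing the tails

**Lemma 4.3.** *There is a $T$-equivariant symplectic isomorphism $Y=\mu^{-1}(S)\cong M$ over $\mathfrak h/W$. It takes $\delta'$ to the grading (C2) of $M$.*

*Proof.* Let $\mathfrak b_-$ and $U_-$ be the lower triangular subalgebra and unipotent subgroup for $H$. Put $Y^+=\mu^{-1}(e+\mathfrak b_-)$. Kostant's isomorphism $U_-\times S\cong e+\mathfrak b_-$ gives $Y^+\cong U_-\times Y$. As $Y^+$ is a level set of the $U_-$-moment map at a character, $\sigma|_{Y^+}$ is the pullback of $\sigma|_Y$.

Let $\mathfrak c$ be the space of monic polynomials $(p_k)_{0<k<n}$, taken over all tails. For a matrix in $e+\mathfrak b_-$, we have
$$p_k=(t-\mu_{kk})p_{k-1}-\sum_{i<k}\mu_{ki}\,p_{i-1}.$$
So the polynomials $p_1,\dots,p_n$ are coordinates on $e+\mathfrak b_-$, subject only to tracelessness. Consequently
$$Y^+\cong Y\times\mathfrak c\quad\text{over }\mathfrak h/W\times\mathfrak c .$$

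Let $\mathcal U\subset\mathfrak h/W\times\mathfrak c$ be the open set on which the roots of $L$ and the weights of $N_1$ are nonzero. It surjects onto $\mathfrak h/W$. By (C3),
$$X|_{\mathcal U}=(M\times\mathcal M_C(L,0))|_{\mathcal U}.$$
We claim that $Y^+|_{\mathcal U}$ is the locus where all $z_{ki}=1$.

On that locus, Lagrange interpolation in (7) gives $\mu_{k,k+1}=1$. The locus is coisotropic, so the iterated brackets of the functions $\mu_{k,k+1}-1$ vanish on it. These brackets are the higher entries of $\mu$. Hence the locus lies in $Y^+$.

Conversely, let $x\in Y^+|_{\mathcal U}$, and obtain $x'$ from $x$ by setting all $z_{ki}=1$. The matrices $\mu(x)$ and $\mu(x')$ lie in $e+\mathfrak b_-$ and have the same $p_k$, so they are equal. Bracketing $\mu_{k,k+1}$ with power sums of the $w_{ki}$ shows that
$$\sum_iw_{ki}^l\,\frac{p_{k-1}(w_{ki})}{p_k'(w_{ki})}\,z_{ki},\qquad 0\le l<k,$$
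are polynomials in $\mu$. They therefore agree at $x$ and $x'$. The Vandermonde determinant gives $z_{ki}(x)=1$, which proves the claim.

Both varieties in the claim are reduced, so we obtain an isomorphism over $\mathcal U$,
$$(M\times\mathfrak c)|_{\mathcal U}\cong(Y\times\mathfrak c)|_{\mathcal U}.$$
It matches the pullbacks of $\sigma_M$ and $\sigma_Y$, hence also their kernels, which are the $\mathfrak c$-directions. The fibres of $\mathcal U\to\mathfrak h/W$ are connected. So the $Y$-component of the isomorphism and the $M$-component of its inverse are independent of the point of $\mathfrak c$. Locally on $\mathfrak h/W$ we may fix that point, and we obtain $M\cong Y$.

The construction is $T$-equivariant. Since $\operatorname{tr}_{V_j}a=0$, the Hamiltonian of $h$ depends only on the $w_{ki}$, so $s^{-h}$ fixes $a$ and $y$. For the same reason, $N_1$ contributes nothing to $\deg y^\lambda$. This identifies $\delta'$. ∎

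Under this isomorphism $q=\frac12\kappa(a,a)$, whose flow is $y^\lambda\mapsto e^{t\kappa(a,\lambda)}y^\lambda$. So the transition function of Proposition 3.1 is (1). The torus $T$ acts faithfully on the irreducible variety $M$, so Lemma 3.2 applies in every twistor fibre. Proposition 3.1 now proves Theorem 1. ∎

## 5. Proof of Theorem 2

We use the following standard facts [KV, N2]; see also [BPW, §2].

- We have $\operatorname{Pic}(Q)\otimes\mathbb C=H^2(Q,\mathbb C)$.
- The universal deformation $b:\mathcal Q\to H^2(Q,\mathbb C)$ is smooth and $\mathbb C^*$-equivariant. It has a relative symplectic form $\sigma_{\rm rel}$ whose period map is the identity.
- $\mathcal Q$ is projective and birational over the spectrum of the positively graded ring $\Gamma(\mathcal Q,\mathcal O)$, and $H^1(\mathcal Q,\mathcal O)=0$.
- Line bundles on $Q$ extend equivariantly to $\mathcal Q$, and ample ones remain ample.

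Choose ample bundles $L_1,\dots,L_k$ whose classes form a basis of $H^2(Q,\mathbb C)$. Let $\mathcal P\to\mathcal Q$ be the associated torsor under $T=(\mathbb C^*)^k$. Thus $\mathfrak t^*=H^2(Q,\mathbb C)$ and
$$R:=\Gamma(\mathcal P,\mathcal O)=\bigoplus_{w\in\mathbb Z^k}\Gamma(\mathcal Q,L^w).$$

The next lemma combines a higher-rank form of Kaledin's twistor deformation with the known argument that Cox rings of varieties of Fano type have klt singularities [GOST].

**Lemma 5.1.** *$X=\operatorname{Spec}R$ is a conical symplectic variety containing $\mathcal P$ as an open subset. The torus $T$ preserves the grading and the symplectic form. Its moment map is a nonzero multiple of $b$, and the reductions of $\mathcal P$ are the symplectic manifolds $Q_b$.*

*Proof.* *The form.* Rescale $b$ by a constant. The period condition then says that $\sigma_{\rm rel}$ is cohomologous, in the relative Čech–de Rham complex, to $\sum b_i\,d\log g^i_{\alpha\beta}$. Here $g^i_{\alpha\beta}$ are transition functions of $L_i$.

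Since $H^1(\mathcal O)=0$, there are local relative primitives $\theta_\alpha$ of $\sigma_{\rm rel}$ for which the forms $\theta_\alpha-\sum b_i\,d\log t_{i\alpha}$ glue on $\mathcal P$. Here $t_{i\alpha}$ are the fibre coordinates. The obstruction to lifting this relative form to a $T$-invariant absolute $1$-form $\theta$ lies in $H^1(\mathcal Q,\mathcal O)^{\oplus k}=0$. We may take $\theta$ homogeneous.

Then $\sigma=d\theta$ has moment map $b$ and restricts to $\sigma_{\rm rel}$ on its level sets. It is therefore nondegenerate.

*The singularities.* Let $\mathbb E$ be the total space of $\bigoplus L_i^{-1}$, and let $D$ be the sum of its coordinate hyperplanes. Then $\mathcal P=\mathbb E\setminus D$ and $K_{\mathbb E}+D\sim0$. By ampleness, $\mathbb E$ is projective and birational over an affine variety.

As $\mathcal Q$ is birational over an affine variety, there is an effective divisor on $\mathcal Q$ linearly equivalent to $-\sum L_i$. Its pullback $D'$ to $\mathbb E$ is linearly equivalent to $D$. For small rational $\epsilon>0$, the pair
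$$\big(\mathbb E,\ (1-\epsilon)D+2\epsilon D'\big)$$
is klt, and its log canonical divisor is $\mathbb Q$-linearly equivalent to $\epsilon D$.

By [BCHM], the ring $\bigoplus_{j\geq0}\Gamma(\mathbb E,jD)$ is finitely generated and its Proj underlies a klt pair. The variety $X$ is the affine open subset of this Proj on which the canonical section of $D$ is nonzero. So $X$ is of finite type and has rational singularities.

The quasi-affine variety $\mathcal P$ is open in $X$. Its complement has codimension at least two, since both have the same functions. Thus $\sigma$ extends to a symplectic form on $X_{\rm reg}$, and $X$ is rational Gorenstein. By [N1] it has symplectic singularities.

*The grading.* The domain $R$ is graded by $\mathbb Z^k\times\mathbb Z$, with degree-zero part $\mathbb C$. A homogeneous unit trivializes some $L^w$. This forces $w=0$, and then the unit is constant. Hence no two nonzero homogeneous elements have opposite nonzero degrees. The cone of degrees is therefore strictly convex, and some cocharacter of $T\times\mathbb C^*$ gives a positive grading. ∎

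Apply Theorem 3 and Proposition 3.1 to $X$, with $H$ trivial and $m_{\mathbb R}=\alpha/2\pi$.

For $x\in\mathcal P$, the cone $C(x)$ contains the ample cone, so $x$ is stable. Conversely, suppose $x\in X$ is semistable. The rational cone $C(x)$ then contains a rational ample class, so $s(x)\neq0$ for a section $s$ of some ample $L^w$. The set $\mathcal P_s$ is affine and has the same functions as $X_s$. Hence $x\in X_s=\mathcal P_s$.

The semistable locus is therefore $\mathcal P$, on which $T$ acts freely. So $X_m=X_m^\circ=Q_b$ for the appropriate $m_{\mathbb C}$, and Proposition 3.1 gives a complete hyperkähler metric. The form $\omega_1$ has the invariant primitive $\frac12\iota_E\omega_1$ on the cone, so Chern–Weil theory gives the reduced Kähler class $2\pi m_{\mathbb R}=\alpha$.

It remains to estimate the volume growth. At a general point of $Q$, the map from $\mathcal Q$ to its affinization is a local isomorphism, so every $L^w$ is generated there by global sections. Points of $\mathcal P$ above it are stable for $m=0$. Hence the zero level of the hyperkähler moment map contains a point $x_0\in X^\circ$ with trivial stabilizer. The moment map is a submersion along the segment $\{\delta_sx_0:1\le s\le2\}$.

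Choose points $x_\epsilon\to x_0$ at level $\epsilon m$. For large $i$, let $q_i\in Q_b$ be the image of $\delta_{2^i}x_{4^{-i}}$. The level sets converge smoothly near the segment, so rescaling gives
$$\operatorname{dist}(q_i,q_{i+1})\le C\,2^i,\qquad\operatorname{vol}B(q_i,2^i)\ge C^{-1}2^{\,i\dim_{\mathbb R}Q}.$$
Summing the first inequality places $B(q_i,2^i)$ inside a ball of radius $C'2^i$ about a fixed point. The volume growth is therefore Euclidean. ∎
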